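# Local asymptotic mixed normality for hidden diffusions: microstructure noise, nonsynchronous sampling and stochastic volatility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local asymptotic mixed normality (LAMN), at rate $n^{1/4}$, for the diffusion parameter of a multidimensional nonlinear diffusion that is observed only indirectly, at high frequency on a fixed interval. The information is explicit, and we construct an estimator that attains the bound. The theorem covers nonsynchronous observations with any additive noise of finite Fisher information, nonlinear observation channels, and stochastic volatility models with leverage observed through prices alone. In particular, it proves Ogihara's conjecture that his quasi-likelihood estimator is efficient for general diffusions under Gaussian noise, and it gives the sharp efficiency bound for the Heston model.

## 1. Introduction

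For diffusions observed without noise, LAMN at rate $\sqrt n$ was proved by Gobet [6]. It was extended to integrated, nonsynchronous and degenerate observations by Gloter and Gobet [4], Ogihara [14], and Fukasawa and Ogihara [3].

With noise the rate is $n^{1/4}$, and the sharp bounds I know concern Gaussian experiments. Gloter and Jacod [5] proved local asymptotic normality for deterministic volatility and Gaussian noise. Reiß [16] and Bibinger, Hautsch, Malec and Reiß [1] obtained nonparametric counterparts, and Szymanski and Takabatake [17] treated fractional Brownian motion. Ogihara [15] constructed an estimator for general diffusions with noisy, nonsynchronous observations. He proved its efficiency in the Gaussian case and conjectured it for general diffusions, noting that LAMN was unknown even for equidistant observations. He also left stochastic volatility open.

For stochastic volatility, Hoffmann [7] found the optimal rate. Vetter [18] and Wang and Mykland [19] proved central limit theorems for estimators of volatility of volatility and of leverage, and Liu [12] determined minimax rates under jumps. I know of no LAMN theorem or sharp constant for these parameters.

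We prove one theorem that covers all these observation schemes. The main new step is an integration by parts in the hidden path, along a vector field that depends on the data. It represents the score as the conditional expectation of a variable that is itself almost a function of the data. No analysis of the nonlinear filter is needed. We borrow the conditioning on block endpoints from [4, 5], the one-step Malliavin estimate from [6], and local Fourier statistics from [16].

## 2. Model and results

Let $O\subset\mathbb R^d$ be open, with $d=d_0+d_1$, $d_0\ge0$ and $d_1\ge1$. Write its points as $x=(s,v)$. Let $\Theta\subset\mathbb R^p$ be compact and convex with nonempty interior. Under $P_\theta$, the process $X=(S,V)$ solves
$$dX_t=b(t,X_t,\theta)\,dt+c(t,X_t,\theta)^{1/2}dW_t,\qquad X_0=x_0,\quad t\in[0,1].$$
In terms of the blocks of $c$, put
$$r=c^{SS},\qquad \beta=c^{VS}r^{-1},\qquad a=c^{VV}-\beta r\beta^\top .$$

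The design consists of times $0=t_0<t_1<\dots\le1$ and marks $m_i\in\{1,\dots,\bar m\}$, all depending on $n$. **The data are the pairs $(S_{t_i},Y_i)$.** Given $X$, the $Y_i$ are independent, with densities $f_{m_i}(\cdot|X_{t_i})$ with respect to a σ-finite measure $\nu$. Either $S$ or $Y$ may be absent. Let $P^n_\theta$ be the law of the data.

Let $I_m(t,x)$ be the Fisher information about $v$ in an independent pair $Z\sim N(0,r(t,x))$, $Y\sim f_m(\cdot|x)$. We assume the following.

**(A1)** The coefficients $b,c$ have continuous derivatives $\partial_t^i\partial_x^j\partial_\theta^k$ for $2i+j\le4$ and $k\le4$. The matrix $c$ is positive definite, $r$ does not depend on $\theta$, and $X$ stays in $O$ almost surely for every $\theta$.

**(A2)** There are continuous functions $\lambda_m>0$ such that, uniformly over $0\le t<t'\le1$ with $t'-t\le n^{-1/2}$,
$$\#\{i:t\le t_i<t',\ m_i=m\}=n\int_t^{t'}\lambda_m+o(\sqrt n).$$

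**(A3)** Each map $x\mapsto\sqrt{f_m(\cdot|x)}$ is $C^1$ into $L^2(\nu)$. There is an algebra $\mathcal C$ of bounded functions, containing the constants and generating the σ-field, such that $x\mapsto\int\chi f_m(\cdot|x)\,d\nu$ is $C^4$ for all $\chi\in\mathcal C$.

**(A4)** For each $(t,s)$, the map $v\mapsto(r(t,s,v),(f_m(\cdot|s,v))_m)$ is injective. The matrix $J(t,x)=\sum_m\lambda_m(t)I_m(t,x)$ is positive definite.

For $\omega\geq0$, put $c_\omega=c+\omega^2\operatorname{diag}(0,J^{-1})$. Evaluating coefficients at $(t,X_t)$, define
$$\mathbb H(\vartheta,\theta)=-\frac1\pi\int_0^1\!\!\int_0^\infty \mathrm{KL}\big(N(0,c_\omega(\theta))\,\big\|\,N(0,c_\omega(\vartheta))\big)\,d\omega\,dt. \tag{1}$$
Under $N(0,c_\omega)$, the $S$-part has law $N(0,r)$, and the $V$-part has conditional law $N(\beta z^S,a+\omega^2J^{-1})$. Hence the integrand and its first two $\vartheta$-derivatives are $O((1+\omega^2)^{-1})$, locally uniformly in $x$. The information $\Gamma=-\nabla^2_\vartheta\mathbb H(\theta,\theta)$ is
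$$\boxed{\ \Gamma_{kl}=\frac1{2\pi}\int_0^1\!\!\int_0^\infty\operatorname{tr}\big(c_\omega^{-1}\,\partial_{\theta_k}c\ c_\omega^{-1}\,\partial_{\theta_l}c\big)(t,X_t,\theta)\,d\omega\,dt.\ }\tag{2}$$
Throughout, $\varepsilon=n^{-1/4}$, and $\mathcal N$ is a standard normal vector independent of $X$.

**Theorem 1.** Assume (A1)–(A4), and let $\theta$ be interior. There are statistics $\Delta_n,\Gamma_n$ such that, under $P_\theta$ and for every $u_n\to u$,
$$\log\frac{dP^n_{\theta+\varepsilon u_n}}{dP^n_\theta}=u^\top\Delta_n-\tfrac12u^\top\Gamma_nu+o_P(1),$$
$$\Gamma_n\xrightarrow{P}\Gamma,\qquad(\Delta_n,X)\Rightarrow(\Gamma^{1/2}\mathcal N,X).$$
Thus LAMN holds whenever $\Gamma>0$ almost surely.

**Theorem 2.** Under (A1)–(A4), there is an estimator $\hat\theta_n$ with the following property. Let $\theta$ be interior. Suppose that, $P_\theta$-almost surely, $\Gamma>0$ and no $\vartheta\ne\theta$ satisfies $c(t,X_t,\vartheta)=c(t,X_t,\theta)$ for all $t$. Then
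$$n^{1/4}(\hat\theta_n-\theta)=\Gamma^{-1}\Delta_n+o_P(1).$$
Moreover, $n^{1/4}(\hat\theta_n-\theta_n)\Rightarrow\Gamma^{-1/2}\mathcal N$ under $P_{\theta_n}$, for every $\theta_n=\theta+\varepsilon u_n$ with $u_n$ bounded.

By Jeganathan's theorems [8, 9], LAMN implies two lower bounds. The limit law of a regular estimator has, given $\Gamma$, the convolution factor $N(0,\Gamma^{-1})$. The local asymptotic minimax risk, for a bounded continuous nondecreasing loss $w$, is at least $Ew(|\Gamma^{-1/2}\mathcal N|)$. Theorem 2 shows that both bounds are attained.

Both theorems also hold for a random observed design that is independent of $W$ and whose law does not depend on $\theta$. It suffices that (A2) hold in probability, possibly with random $\lambda_m$. See Section 7.

### Noisy, nonsynchronous observations

Take $d_0=0$. Let an observation with mark $m\le d$ be the $m$-th coordinate of $X$ plus independent noise. Suppose this noise has an absolutely continuous density with finite Fisher information $\mathcal I_m$. Then (A3) holds with $\mathcal C=C_b^\infty$, and (A4) holds with
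$$J=\operatorname{diag}(\lambda_m\mathcal I_m).$$
Simultaneous observations of several coordinates are allowed here (Section 7).

**Corollary 3 (Ogihara's conjecture).** Consider the diffusion model of [15], with coefficients satisfying (A1), under the hypotheses of Theorem 2.1 there. If the noise is Gaussian, the model is LAMN in the diffusion parameter, with information equal to the matrix $\Gamma_1$ of [15]. Ogihara's estimator therefore has the efficient limit law.

Our lower bound treats the noise variances $v_m$ as known. It applies a fortiori when they are unknown, and his estimator attains it without knowing them.

For non-Gaussian noise the conclusion changes. Suppose $v_m\mathcal I_m=\varkappa$ for all $m$; then $\varkappa>1$. Rescaling $\omega$ in (2) shows that the optimal covariance is $\varkappa^{-1/2}$ times the Gaussian-noise bound, which is the covariance of Ogihara's estimator for every noise law he allows. For Laplace noise the improvement is a factor $\sqrt2$.

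### Stochastic volatility

Take $d_0=d_1=1$, and observe only the log-prices $S_{i/n}$, with $r=v$. Then $J=1/(2v^2)$. With dots denoting derivatives in the parameter direction $u$, formula (2) becomes
$$u^\top\Gamma u=\int_0^1\Big(\frac{\dot a^2}{8a^{3/2}}+\frac{\dot\beta^2V_t}{2a^{1/2}}\Big)\frac{dt}{\sqrt2\,V_t}.$$
For example, consider the Heston model
$$dS=-\tfrac12V\,dt+\sqrt V\,dW^1,\qquad dV=\kappa(\bar v-V)\,dt+\sqrt V(\beta\,dW^1+\alpha\,dW^2),$$
with $\theta=(\alpha,\beta)$, and with $\alpha>0$ and $2\kappa\bar v\ge\alpha^2+\beta^2$ on $\Theta$. Both theorems apply, and
$$\Gamma=\Big(\frac1{2\sqrt2\,\alpha}\int_0^1V_t^{-1/2}dt\Big)\,\mathrm{Id}_2 .$$

**Scope.** The estimator of Theorem 2 uses the densities $f_m$. Its tuning parameters vary slowly with $n$, at a rate that we do not quantify. Stochastic volatility with noisy prices violates (A4) and is not covered.

## 3. Preparations

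Until the end of Section 6 we fix three tuning parameters: a compact set $\mathcal K\subset O$, an integer $L\ge2$, and a small accuracy $\eta>0$.

For random variables, $O(\cdot)$ denotes a bound in every $L^q$, $q<\infty$. Such bounds are uniform in $\theta$, the time index and the starting point. Constants may depend on the tuning parameters unless stated otherwise.

### 3.1 Localization

The law of $X$ is weakly continuous in $\theta$. So the probability of staying in a given open set is lower semicontinuous in $\theta$. By Dini's argument, for each $\delta>0$ there is a compact $\mathcal K_0\subset O$ with
$$\inf_\theta P_\theta(X_t\in\mathcal K_0\text{ for all }t)\ge1-\delta.$$
Let $\mathcal K$ be a compact neighbourhood of $\mathcal K_0$. Choose $\varrho\in C_c^\infty(O;[0,1])$ equal to one near $\mathcal K$.

Replace $(b,c)$ by $(\varrho b,\varrho c+(1-\varrho)\mathrm{Id})$. Replace $\sqrt{f_m}$ by $\sin(\pi\varrho/2)\sqrt{f_m}$, and put the missing mass on a new point at which all $\chi$ are set to zero. The joint law of the path and the data changes by at most $\delta$ in total variation.

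We work in this *localized model*. It is uniformly elliptic on $\mathbb R^d$, with bounded coefficients, derivatives and Fisher informations.

### 3.2 One step

Let $q(z;t,h,x,\theta)$ be the density of $Z=h^{-1/2}(X_{t+h}-x)$ given $X_t=x$. By classical parabolic theory [2, 6], $q$ is positive and $C^1$ in $(z,x,\theta)$. For fixed $h$, it and these derivatives have Gaussian bounds in $z$. Let $\varphi_c$ be the $N(0,c)$ density.

**Lemma 4.** For any first derivative $\partial$ in $z$, $x$ or $\theta$,
$$\partial\log q(Z)=\partial\log\varphi_{c(t,x,\theta)}(Z)+O(\sqrt h).$$

*Proof.* Put $\sigma=c^{1/2}$. After rescaling, $Z=z_1$, where $z_0=0$ and
$$dz_u=\sqrt h\,b(t+hu,x+\sqrt h z_u)\,du+\sigma(t+hu,x+\sqrt h z_u)\,dW_u .$$
Apply the Burkholder and Gronwall inequalities to this equation and its derivatives. They give $Z-\sigma(t,x)W_1=O(\sqrt h)$ in the Malliavin spaces $\mathbb D^{2,q}$, and the same bound in $\mathbb D^{1,q}$ for its $x$- and $\theta$-derivatives. By uniform ellipticity, the inverse Malliavin matrix $\gamma^{-1}$ of $Z$ is $O(1)$.

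Let $H(F)$ be the Skorokhod integral of $F^\top\gamma^{-1}DZ$. Integration by parts [13, §2.1] gives
$$\partial_{z_l}\log q(Z)=-E[H(\mathbf e_l)|Z],\qquad \partial_{x,\theta}\log q(Z)=E[H(\partial_{x,\theta}Z)|Z].$$
By Meyer's inequalities, these weights differ by $O(\sqrt h)$ from their values at $h=0$. Those values are the polynomials $\partial\log\varphi_c$ evaluated at $\sigma W_1$. Evaluating them at $Z$ instead costs $O(\sqrt h)$. Now condition on $Z$. ∎

### 3.3 Finitely many features

Let $\psi_m=2\partial_v\sqrt{f_m}/\sqrt{f_m}$ on $\{f_m>0\}$, and zero elsewhere. For a finite vector $\chi$ of elements of $\mathcal C$, put $\Xi=(Z\otimes Z,\chi(Y))$, where $(Z,Y)$ is the pair defining $I_m$. Let $\mu_m(t,x)$ and $C_m(t,x)$ be the mean and covariance of $\Xi$.

**Lemma 5.** The vector $\chi$ can be chosen so that:

(a) There are smooth matrix functions $\varpi_m$ such that, for $x\in\mathcal K$, the function $\tilde\psi_m=\varpi_m(x)(\chi-\int\chi f_m(\cdot|x)d\nu)$ is within $\eta$ of $\psi_m(\cdot|x)$ in $L^2(f_m(\cdot|x))$.

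(b) There is $\Phi\in C_b^2$ with $\Phi(t,s,(\mu_m(t,x))_m)=x$ on $[0,1]\times\mathcal K$.

*Proof.* By the monotone class theorem, $\mathcal C$ is dense in $L^2$ of every finite measure and separates finite measures.

(a) At a given $x$, density gives an approximation with error less than $\eta$. The same matrix works near $x$, because $\sqrt{f_m}$ and $\psi_m\sqrt{f_m}=2\partial_v\sqrt{f_m}$ are continuous in $L^2(\nu)$. Patch finitely many such matrices by a partition of unity.

(b) We have $\partial_v\int\chi f_m=\int\chi\psi_m^\top f_m$. Since $J>0$, finitely many features make the map $(t,x)\mapsto(t,s,(\mu_m)_m)$ an immersion at a given point, hence injective near it. By compactness, finitely many features give an immersion on $[0,1]\times\mathcal K$ that separates all sufficiently close pairs. By (A4) and compactness, finitely many more separate the remaining pairs. An injective $C^2$ immersion of a compact set has local $C^2$ left inverses. Patch these by a partition of unity in the target. ∎

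The score $\partial_v\log\varphi_r(Z)$ is linear in $Z\otimes Z-r$. So there is a matrix $\Pi_m(t,x)$ with
$$\Pi_m(\Xi-\mu_m)=\partial_v\log\varphi_r(Z)+\tilde\psi_m(Y).$$
Define
$$J_0=\sum_m\lambda_m\Pi_m\partial_s\mu_m,\qquad J_1=\sum_m\lambda_m\Pi_m\partial_v\mu_m,\qquad J_2=\sum_m\lambda_m\Pi_mC_m\Pi_m^\top .$$
Since $\partial_v\mu_m$ is the covariance of $\Xi$ with the score, Cauchy–Schwarz gives
$$|J_1-J|+|J_2-J|\le C\eta\quad\text{on }[0,1]\times\mathcal K, \tag{3}$$
with $C$ independent of $\eta$ and $\chi$. We take $\eta$ small enough that $J_1$ and $J_2$ are invertible.

## 4. The contrast function

Let $k_n=\lfloor\sqrt n/L\rfloor$. Let $\bar t_k$ be the last design time not exceeding $k/k_n$, and put $x_k=X_{\bar t_k}$. Block $k$ is $[\bar t_k,\bar t_{k+1}]$, for $0\le k<k_n$. Let $\mathcal F_k$ be generated by the path up to $\bar t_k$ and the $Y_i$ with $t_i<\bar t_k$.

Inside one block we condition on $x_k=x$ and renumber the times as $t_0<\dots<t_K$. Sums over $i$ run over $0\le i<K$ unless indicated. Put
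$$h_i=t_{i+1}-t_i,\qquad \tau_i=\frac{t_i-t_0}{\varepsilon^2},\qquad \delta_i=\frac{h_i}{\varepsilon^2},$$
$$\xi_i=\frac{X_{t_i}-x}{\varepsilon},\qquad Z_i=\frac{\xi_{i+1}-\xi_i}{\sqrt{\delta_i}},\qquad \Xi_i=(Z_i^S\otimes Z_i^S,\chi(Y_i)).$$
By (A2) and Cauchy–Schwarz,
$$\tau_K\to L,\qquad \max_i\delta_i\to0,\qquad K\le C\varepsilon^{-2},\qquad \sum_i\sqrt{h_i}\le C. \tag{4}$$
Let $E_i$ denote conditional expectation given the path up to $t_i$ and the $Y$'s strictly before $t_i$. Let $M^m$ be the martingale with increments $\varepsilon1_{\{m_i=m\}}(\Xi_i-E_i\Xi_i)$.

Set
$$\omega_j=\pi j/L,\qquad e_j(\tau)=\sqrt{2/L}\sin\omega_j\tau,\qquad \tilde e_j(\tau)=\sqrt{2/L}\cos\omega_j\tau.$$
Let $\bar\Xi^m$ be the average of the $\Xi_i$ with mark $m$. For $1\le j\le L^2$, define
$$\zeta_j=\sum_ie_j(\tau_i)(\xi_{i+1}-\xi_i),\qquad U_j^m=\varepsilon\sum_{i:m_i=m}\tilde e_j(\tau_i)(\Xi_i-\bar\Xi^m).$$
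The vector $\mathbf U_k$ of all $\zeta_j^S$ and $U_j^m$ is a function of the data. So are the pilot estimates
$$\hat x_0=x_0,\qquad \hat x_{k+1}=\Phi(\bar t_k,S_{\bar t_k},(\bar\Xi^m)_m).$$

Let $\mathbf C_k(x,\theta)$ be the covariance that $\mathbf U_k$ has in the following linear model, with all coefficients frozen at $(\bar t_k,x,\theta)$. The process $X-x$ is Brownian with covariance $c$, and $\Xi_i$ equals $\mu_{m_i}+\partial_x\mu_{m_i}(X_{t_i}-x)$ plus independent centred noise of covariance $C_{m_i}$. This matrix uses the actual design, which is why (A2) needs no rate.

**Lemma 6.**

(a) $\mathbf U_k=O(1)$ and $E[\mathbf U_k\mathbf U_k^\top]=\mathbf C_k(x,\theta)+O(\varepsilon^2)$.

(b) If $x\in\mathcal K$, then $\hat x_{k+1}-x_{k+1}$ is $O(\varepsilon)$ and has mean $O(\varepsilon^2)$.

(c) Along any sequence of blocks for which $(\bar t_k,x,\theta)$ converges, $(\xi,(M^m)_m)$ converges in law to independent Brownian motions on $[0,L]$, with covariances $c$ and $\lambda_mC_m$. Jointly,
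$$\zeta_j\to\int e_j\,d\xi,\qquad U_j^m\to\int\tilde e_j\,dM^m-\omega_j^{-1}\lambda_m\partial_x\mu_m\int e_j\,d\xi,$$
and the discrete integrals of $\xi$ against $M^m$ converge to Itô integrals. All joint moments converge.

*Proof.* Itô's formula gives
$$E_i\Xi_i=\mu_{m_i}(t_i,X_{t_i})+O(h_i),\qquad \operatorname{Cov}_i\Xi_i=C_{m_i}(t_i,X_{t_i})+O(\sqrt{h_i}).$$
For $g\in C_b^{1,2}$ and $t$ in the block, it also gives
$$Eg(t,X_t)=g(t_0,x)+O(\varepsilon^2). \tag{5}$$
Write $U_j^m=\varepsilon\sum_iw_i\Xi_i$, where the weights are bounded, vanish off mark $m$, and sum to zero. With the bounded function $w(t)=\varepsilon^2\sum_{t_i\ge t}w_i$, summation by parts yields
$$U_j^m=\varepsilon\sum_iw_i(\Xi_i-E_i\Xi_i)+\varepsilon^{-1}\int w(t)\,d\mu_m(t,X_t)+O(\varepsilon^3). \tag{6}$$
The integral term is $\varepsilon^{-1}\int w\,\partial_x\mu_m\,\sigma\,dW$, plus a deterministic term of order $\varepsilon$, plus $O(\varepsilon^2)$. The variable $\zeta_j^S$ has the same form as this integral term.

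The deterministic terms are orthogonal to the martingales. Up to $O(\varepsilon^2)$, second moments are therefore expected brackets. By (4) and (5), freezing the coefficients in these brackets costs $O(\varepsilon^2)$.

It remains to bound the cross brackets of the two types of martingale. The $\chi$-part contributes zero. The $Z^S\otimes Z^S$-part contributes $O(h_i)$ per step, because third Gaussian moments vanish. The total is $O(\varepsilon^2)$, which proves (a).

Similarly, $\bar\Xi^m-\mu_m(t_0,x)$ and $x_{k+1}-x$ are $O(\varepsilon)$ with means $O(\varepsilon^2)$. Taylor's formula for $\Phi$ gives (b).

For (c), the brackets converge by (A2) and the estimates above, and Lyapunov's condition holds by (4). Apply the martingale functional central limit theorem and the convergence theorem for stochastic integrals [10]. In (6), $w$ converges in rescaled time to $-\lambda_me_j/\omega_j$. Burkholder's inequality bounds all moments. ∎

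For $x$ near $\mathcal K$, define
$$R_j=-J_1^{-1}\Big(\omega_j\sum_m\Pi_mU_j^m+J_0\zeta_j^S\Big).$$
Here coefficients are evaluated at $(\bar t_k,x)$, and $\lambda_m$ is replaced by the empirical block intensity $\varepsilon^2\#\{i:m_i=m\}/L$. Put $M=\sum_m\Pi_mM^m$. In the limit of Lemma 6(c), $M$ has covariance $J_2$ and
$$R_j=\zeta_j^V-\omega_jJ_1^{-1}M_j,\qquad M_j=\int\tilde e_j\,dM. \tag{7}$$
The limiting pairs $(\zeta_j^S,R_j)$ are thus independent and Gaussian, with covariances
$$c+\omega_j^2\operatorname{diag}(0,J_1^{-1}J_2J_1^{-\top}). \tag{8}$$

Write $(\zeta_j^S,R_j)_{j\le L^2}=\mathbf W_k(x)\mathbf U_k$. Let $\ell_k(x,\vartheta)$ be the log density of $N(0,\mathbf W_k\mathbf C_k(x,\vartheta)\mathbf W_k^\top)$ at this vector. By (8), the covariance is uniformly positive definite for large $n$. Each component of $T_k=\nabla_\theta\ell_k$ has the form
$$T_k(x,\theta)=\operatorname{tr}\big[\mathbf Q_k(x,\theta)\big(\mathbf U_k\mathbf U_k^\top-\mathbf C_k(x,\theta)\big)\big]. \tag{9}$$
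The matrices $\mathbf Q_k$ and $\mathbf C_k$ are deterministic and bounded, together with two $x$-derivatives. We extend $\mathbf Q_k$ to $\mathbb R^d$ using a smooth cutoff equal to one on $\mathcal K$.

Finally, define
$$\mathcal E_n=\{\operatorname{dist}(\hat x_k,\mathcal K^c)>\sqrt\varepsilon\text{ for all }k\},$$
$$\mathbb H_n(\vartheta)=1_{\mathcal E_n}\,\varepsilon^2\sum_k\ell_k(\hat x_k,\vartheta),\qquad \Delta_n(\vartheta)=\varepsilon^{-1}\nabla\mathbb H_n(\vartheta).$$

## 5. The score of a block is almost observable

Let $q_i$ be the density $q$ for step $i$. Let $l_i^z,l_i^v,l_i^\theta$ be its logarithmic derivatives in $z^V$, $v$ and $\theta$, evaluated at $Z_i$. They are martingale differences and are $O(1)$. Put $\psi_i=\psi_{m_i}(Y_i|X_{t_i})$.

Let $\mathcal G_k$ be generated by $x_k$, $x_{k+1}$ and $(S_{t_i},Y_i)_{i<K}$. The score of the block with its endpoints revealed is
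$$g_k=E\Big[\sum_il_i^\theta\,\Big|\,\mathcal G_k\Big].$$

**Proposition 7.** There is a constant $C_*$, depending on $\mathcal K$ but not on $L$, with the following property. For each $L$ and all sufficiently small $\eta$,
$$\limsup_n\ \sup_{k,\ x\in\mathcal K,\ \theta}\operatorname{tr}\operatorname{Var}\big(g_k-T_k(x,\theta)\,\big|\,x_k=x\big)\le C_*.$$

The variance of $T_k$ is of order $L$, so this error is relatively small on long blocks. We treat one component of $\theta$ at a time, and denote its derivative by a dot.

### Step 1. Integration by parts

The joint density of $(\xi_1,\dots,\xi_K,Y_0,\dots,Y_{K-1})$ is
$$\mathsf p\propto\prod_iq_i(Z_i;x+\varepsilon\xi_i)\,f_{m_i}(Y_i|x+\varepsilon\xi_i).$$
Let $D=(D_0,\dots,D_K)$ be $\mathbb R^{d_1}$-valued functions of these variables, with $D_0=0$. Assume they are $C^1$ in $\xi^V$, and that they and their derivatives grow polynomially in $\xi$, uniformly in $Y$. Put $\operatorname{div}D=\sum_{i=1}^K\operatorname{div}_{\xi_i^V}D_i$ and
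$$\mathcal A(D)=\frac{\operatorname{div}(D\mathsf p)}{\mathsf p}=\operatorname{div}D+\sum_i\frac{D_{i+1}-D_i}{\sqrt{\delta_i}}\cdot l_i^z+\varepsilon\sum_iD_i\cdot(l_i^v+\psi_i). \tag{10}$$
Then
$$E[\mathcal A(D)|\mathcal G_k]=0\qquad\text{if }D_K=0. \tag{11}$$
Indeed, a bounded $\mathcal G_k$-measurable test function does not depend on $\xi_1^V,\dots,\xi_{K-1}^V$, so each divergence integrates to zero. This is justified by the Gaussian bounds on $q_i$, and by the fact that $f_m$ is $C^1$ into $L^1(\nu)$ with bounded derivative $\psi_mf_m$.

For a $d_1\times d$ matrix $A=(A^S,A^V)$, define
$$\kappa_i(A)=\operatorname{tr}A^V+(AZ_i)\cdot l_i^z .$$
This is a martingale difference when $A$ is known at time $t_i$. Define the matrix $\Omega(t,x)$ by
$$\Omega z=\dot\beta z^S+\tfrac12\dot a\,a^{-1}(z^V-\beta z^S).$$
Define $\Omega[w]$ in the same way, using the $v$-derivative in direction $w$ in place of the dot. A subscript $i$ on a coefficient means evaluation at $(t_i,X_{t_i})$. Coefficients without that subscript are now frozen at $(t_0,x)$.

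Differentiating $\varphi_c(z)=\varphi_r(z^S)\varphi_a(z^V-\beta z^S)$ and applying Lemma 4, we obtain
$$\begin{aligned}
l_i^z&=-a_i^{-1}(Z_i^V-\beta_iZ_i^S)+O(\sqrt{h_i}),\\
l_i^\theta&=-\kappa_i(\Omega_i)+O(\sqrt{h_i}),\\
w\cdot l_i^v&=w\cdot\partial_v\log\varphi_{r_i}(Z_i^S)-\kappa_i(\Omega_i[w])+w\cdot O(\sqrt{h_i}).
\end{aligned}\tag{12}$$

### Step 2. Removing the squared hidden increments

Call $F$ *admissible* if it is a linear combination, with bounded deterministic coefficients, of $1$ and the coordinates of
$$\xi_K,\qquad \bar\xi=\tau_K^{-1}\sum_i\delta_i\xi_i,\qquad \zeta_1,\dots,\zeta_{L^2},\qquad \mathbf U_k.$$
Such an $F$ is $O(1)$. Its derivatives $\partial F/\partial\xi_i^V$ are deterministic, and their norms have a bounded sum over $1\le i\le K$.

Given $X$, we can write $F-E[F|X]=\sum_i\alpha_i$, where $\alpha_i$ is a centred function of $Y_i$ and $|\alpha_i|\le C\varepsilon$. Let $\gamma_i=\gamma_i(X,Y_i)$ be centred given $X$. Expanding the product and using conditional independence gives
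$$E\Big[F^2\Big(\sum_i\gamma_i\Big)^2\Big|X\Big]\le\big(6E[F^2|X]+C\varepsilon^2\big)\sum_iE[\gamma_i^2|X]. \tag{13}$$
This inequality is why two moments of $\psi_i$ suffice.

**Lemma 8.** Let $F$ be admissible. Let $A_i(\xi)$ be deterministic $C^1$ matrix functions with $|A_i|+|\nabla A_i|\le C\varepsilon(1+|\xi|)$. Then
$$\Big\|E\Big[F\sum_i\kappa_i(A_i(\xi_i))\,\Big|\,\mathcal G_k\Big]\Big\|_2\le C\varepsilon .$$

*Proof.* Put
$$P_i=\sum_{j<i}A_j(\xi_j)(\xi_{j+1}-\xi_j),\qquad \tilde P_i=P_i-\frac{\tau_i}{\tau_K}P_K.$$
By Burkholder's inequality both are $O(\varepsilon)$. Also $\tilde P_0=\tilde P_K=0$ and $\operatorname{div}P=\sum_i\operatorname{tr}A_i^V$. By (10),
$$\begin{aligned}
\mathcal A(F\tilde P)-F\sum_i\kappa_i(A_i)={}&\sum_i\frac{\partial F}{\partial\xi_i^V}\cdot\tilde P_i-F\operatorname{div}\Big(\frac{\tau}{\tau_K}P_K\Big)\\
&-\frac F{\tau_K}P_K\cdot\sum_i\sqrt{\delta_i}\,l_i^z+F\varepsilon\sum_i\tilde P_i\cdot(l_i^v+\psi_i).
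\end{aligned}$$
The first term is $O(\varepsilon)$ by admissibility.

The divergence in the second term is a sum of components of derivatives of $P_K$ along the shifts $\xi_i\mapsto\xi_i+(\tau_i/\tau_K)\mathbf e_l$. Such a derivative equals
$$\sum_j\frac{\tau_j}{\tau_K}\,\partial_lA_j(\xi_j)(\xi_{j+1}-\xi_j)+\sum_j\frac{\delta_j}{\tau_K}A_j(\xi_j)\mathbf e_l=O(\varepsilon).$$

After taking $F$ and $P_K$ outside the sums, the terms in $l_i^z$ and $l_i^v$ are martingale transforms. They contribute $O(\varepsilon)$. The term in $\psi_i$ has $L^2$ norm at most $C\varepsilon$ by (13). Now apply (11). ∎

### Step 3. The vector field

Put $\Sigma_j=a+\omega_j^2J^{-1}$ and $\rho_j=\Sigma_j^{-1}(R_j-\beta\zeta_j^S)$. Define
$$F_j=\omega_j^{-1}a\Sigma_j^{-1}\Omega\zeta_j-\tfrac12\omega_jJ^{-1}\Sigma_j^{-1}\dot a\rho_j,$$
$$D_i^\circ=\Omega(\xi_i-\bar\xi)+\sum_{j\le L^2}F_j\,\tilde e_j(\tau_i). \tag{14}$$
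With $\phi^-(\tau)=(1-\tau)_+$ and $\phi^+(\tau)=(1-\tau_K+\tau)_+$, set
$$D_i=D_i^\circ-\phi^-(\tau_i)D_0^\circ-\phi^+(\tau_i)D_K^\circ .$$
Then $D_0=D_K=0$. Moreover,
$$D_i=\Omega\xi_i+\sum_\alpha F_\alpha\phi_\alpha(\tau_i),$$
a finite sum with admissible vectors $F_\alpha$ and Lipschitz functions $\phi_\alpha\in\{1,\tilde e_j,\phi^\pm\}$. In particular, $\operatorname{div}D$ is deterministic.

By (10) and (11), $g_k$ is a constant plus the $\mathcal G_k$-conditional expectation of
$$\sum_i\big(l_i^\theta+\kappa_i(\Omega)\big)+\sum_\alpha F_\alpha\cdot\sum_i\frac{\phi_\alpha(\tau_{i+1})-\phi_\alpha(\tau_i)}{\sqrt{\delta_i}}\,l_i^z+\varepsilon\sum_iD_i\cdot(l_i^v+\psi_i).$$
We simplify the three sums using (12).

*First sum.* The terms $l_i^\theta+\kappa_i(\Omega_i)$ are martingale differences of size $O(\sqrt{h_i})$, so their sum is $O(\varepsilon)$. Lemma 8 removes the remainder $\sum_i\kappa_i(\Omega-\Omega_i)$.

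*Second sum.* Put $B=\xi^V-\beta\xi^S$. Replacing $l_i^z$ by $-a^{-1}(B_{i+1}-B_i)/\sqrt{\delta_i}$ costs $O(\varepsilon)$. Here we use $\sum_i\sqrt{\delta_ih_i}=\varepsilon\tau_K$ for the error in (12), and Burkholder's inequality to freeze the coefficients.

*Third sum.* The errors in (12) total $O(\varepsilon)$ by (4). Lemma 8 removes $\sum_i\kappa_i(\varepsilon\Omega_i[D_i])$, applied to each term of $D$. What remains is
$$\varepsilon\sum_iD_i\cdot\big(\partial_v\log\varphi_{r_i}(Z_i^S)+\psi_i\big).$$
We replace this by $\sum_iD_i\cdot\Delta M_i$, where $\Delta M_i=\varepsilon\Pi_{m_i}(\Xi_i-E_i\Xi_i)$. In the $Z^S$-part the cost is $O(\varepsilon)$, by Burkholder's inequality for each term of $D$.

In the $Y$-part, the error in $\psi_i$ is centred given $X$. Its conditional second moment is bounded, and by Lemma 5(a) and continuity it is at most $\eta^2+o_P(1)$, uniformly in $i$. So (13) bounds the $L^2$ cost by $C_L\eta+o(1)$. The constant $C_L$ does not depend on $\eta$ or $\chi$, because by (7) the limits of $E|F_\alpha|^2$ depend on the features only through $J_1,J_2$.

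We have shown that, up to a constant and an $L^2$ error of at most $C_L\eta+o(1)$, $g_k$ equals $E[G|\mathcal G_k]$, where
$$G=\sum_iD_i\cdot\Delta M_i-\sum_\alpha F_\alpha\cdot a^{-1}\sum_i\frac{\phi_\alpha(\tau_{i+1})-\phi_\alpha(\tau_i)}{\delta_i}(B_{i+1}-B_i).$$
Since $T_k$ is $\mathcal G_k$-measurable, it suffices to bound $\operatorname{Var}(G-T_k)$.

### Step 4. The limit calculation

By compactness we may assume that $(\bar t_k,x,\theta)$ converges. By Lemma 6(c), $\operatorname{Var}(G-T_k)$ converges to the corresponding variance for independent Brownian motions $\xi$ and $M$.

For fixed $L$, this limit depends on the features only through $(J_1,J_2)$, and it is continuous in these matrices and in the frozen coefficients. By (3), for small enough $\eta$ we may therefore set $J_1=J_2=J$ at a cost of at most $1$.

For a Lipschitz function $\phi$, put
$$N(\phi)=\int\phi\,dM-a^{-1}\int\phi'\,dB.$$
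In the limit model, $\zeta_j$ and $M_j$ are defined for all $j\ge1$. The cosine coefficients of $\xi-\bar\xi$ are $-\zeta_j/\omega_j$. Hence
$$G=-\sum_{j\ge1}\omega_j^{-1}M_j\cdot\Omega\zeta_j+\sum_{j\le L^2}F_j\cdot N(\tilde e_j)-D^\circ(0)\cdot N(\phi^-)-D^\circ(L)\cdot N(\phi^+). \tag{15}$$

Fix $j\le L^2$ and drop it from the notation. Put $\tilde B=\zeta^V-\beta\zeta^S$. Then
$$N=N(\tilde e_j)=M+\omega a^{-1}\tilde B,\qquad \Sigma\rho=\tilde B-\omega J^{-1}M.$$
Solving these two equations gives
$$-\omega^{-1}M=\rho-\omega^{-1}\Sigma^{-1}aN,\qquad a^{-1}\tilde B=\rho+\omega\Sigma^{-1}J^{-1}N .$$
Since $\Omega\zeta=\dot\beta\zeta^S+\frac12\dot aa^{-1}\tilde B$, the definition of $F_j$ yields the exact identity
$$-\omega^{-1}M\cdot\Omega\zeta+F\cdot N=\rho^\top\dot\beta\zeta^S+\tfrac12\rho^\top\dot a\rho. \tag{16}$$
Up to a constant, the right side is the score of the law $R\,|\,\zeta^S\sim N(\beta\zeta^S,\Sigma)$. Summed over $j\le L^2$, it is the limit of $T_k$.

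Thus, up to a constant, $G-T_k$ consists of the tail $j>L^2$ in (15) and the two boundary terms. In the following bounds, $C$ does not depend on $L$. The tail has variance at most
$$C\sum_{j>L^2}\omega_j^{-2}\le C.$$
For $j\le L^2$, the $j$-th cosine coefficient of $D^\circ$ is
$$F_j-\omega_j^{-1}\Omega\zeta_j=-\omega_jJ^{-1}\Sigma_j^{-1}\big(\Omega\zeta_j+\tfrac12\dot a\rho_j\big).$$
For $j>L^2$ it is $-\omega_j^{-1}\Omega\zeta_j$. These coefficients are independent centred Gaussian vectors, with second moments at most $C/(1+\omega_j^2)$. Therefore
$$E|D^\circ(0)|^2+E|D^\circ(L)|^2\le\frac CL\sum_{j\ge1}\frac1{1+\omega_j^2}\le C.$$
The variables $N(\phi^\pm)$ are also Gaussian with bounded variances. By Cauchy–Schwarz, the boundary terms are bounded in $L^2$, uniformly in $L$. Requiring also $\eta\le1/C_L$ proves Proposition 7. ∎

## 6. Summing the blocks

**Proposition 9.** The tuning parameters can be chosen to depend on $n$, but not on $\theta$, so that the following hold uniformly in $\theta\in\Theta$. Here $P'_\theta$ is the localized model, $\mathcal S_n(\theta)$ is the score of its data, and $\hat X^n$ is the linear interpolation of the $\hat x_k$.

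1. $\|P'_\theta-P_\theta\|_{TV}\to0$, $P_\theta(\mathcal E_n)\to1$, and $\|\hat X^n-X\|_\infty\to0$ in probability.
2. $E'_\theta\big[1_{\mathcal E_n}|\varepsilon\mathcal S_n(\theta)-\Delta_n(\theta)|\big]\to0$.
3. $\mathbb H_n-\mathbb H_n(\theta)\to\mathbb H(\cdot,\theta)$ in $C^2(\Theta)$, in $P_\theta$-probability.
4. $\Delta_n(\theta)$ is tight under $P_\theta$.

*Proof.* First keep the tuning fixed, and work in the localized model.

*The pilot.* Put $d_k=(\hat x_k-x_k)1\{x_{k-1}\in\mathcal K\}$ for $k\ge1$, and take this error to be zero for $k=0$. By Lemma 6(b), the event
$$\mathcal B_n=\{\max_k|d_k|>\sqrt\varepsilon\}$$
has probability smaller than every power of $\varepsilon$. On $\mathcal E_n\setminus\mathcal B_n$, induction gives $x_k\in\mathcal K$ and $\hat x_k=x_k+d_k$ for all $k$. Conversely, for large $n$, $\mathcal E_n$ holds on $\{X\subset\mathcal K_0\}\setminus\mathcal B_n$. This gives part 1 up to errors of order $\delta$.

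*Replacing the pilot.* By (9) and Lemma 6(a),
$$E[T_k(x_k)|\mathcal F_k]=O(\varepsilon^2),\qquad E[\nabla_xT_k(x_k)|\mathcal F_k]=\mathsf b_k(x_k)+O(\varepsilon^2),$$
where $\mathsf b_k=-\operatorname{tr}(\mathbf Q_k\nabla_x\mathbf C_k)$ is bounded and Lipschitz. Taylor's formula and Lemma 6(b) give, for $k\geq1$,
$$\begin{aligned}
T_k(x_k+d_k)-T_k(x_k)={}&\big(\nabla_xT_k(x_k)-E[\nabla_xT_k(x_k)|\mathcal F_k]\big)d_k\\
&+\mathsf b_k(x_{k-1})\big(d_k-E[d_k|\mathcal F_{k-1}]\big)+O(\varepsilon^2).
\end{aligned}$$
The first two terms are each martingale differences of size $O(\varepsilon)$. Since $k_n\le\varepsilon^{-2}/L$, on $\mathcal E_n\setminus\mathcal B_n$ we obtain
$$\Delta_n(\theta)=\mathcal M_n+O(\varepsilon),\qquad \mathcal M_n=\varepsilon\sum_k1_{\{x_k\in\mathcal K\}}\big(T_k(x_k)-E[T_k(x_k)|\mathcal F_k]\big). \tag{17}$$

*The score.* The score of the data is the conditional expectation of the sum of all $l_i^\theta$. Given all the $x_k$, the blocks are independent. Hence
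$$\mathcal S_n(\theta)=E\Big[\sum_kg_k\,\Big|\,\text{data}\Big].$$
The $g_k$ are martingale differences. By orthogonality and Proposition 7,
$$E\Big|\varepsilon\sum_k1_{\{x_k\in\mathcal K\}}g_k-\mathcal M_n\Big|^2\le C_*/L+o(1).$$
All the variables involved have $L^2$ norms polynomial in $n$, so $\mathcal B_n$ contributes $o(1)$ to $L^1$ norms. Both $\mathcal E_n$ and $\Delta_n$ are determined by the data. Jensen's inequality now gives
$$\limsup_n\sup_\theta E'_\theta\big[1_{\mathcal E_n}|\varepsilon\mathcal S_n-\Delta_n|\big]\le\sqrt{C_*/L}. \tag{18}$$

*The contrast.* The $\vartheta$-derivatives of $\ell_k$ of order at most three are affine in $\mathbf U_k\mathbf U_k^\top$, with coefficients that are bounded and Lipschitz in $x$. In $\mathbb H_n$ and its first two derivatives, we may therefore replace $\hat x_k$ by $x_k$. By Lemma 6(a) and martingale orthogonality, we may then replace $\mathbf U_k\mathbf U_k^\top$ by $\mathbf C_k(x_k,\theta)$. The bound on third derivatives makes both replacements uniform in $\vartheta$.

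So, on $\{X\subset\mathcal K_0\}$, the function $\mathbb H_n-\mathbb H_n(\theta)$ converges in $C^2$, in probability, to
$$\mathbb H^{L,\eta}=-\frac1L\sum_{j\le L^2}\int_0^1\mathrm{KL}_j\,dt.$$
Here $\mathrm{KL}_j$ is the divergence in (1), computed with the covariances (8). By (3) and the bound following (1), these Riemann sums converge to $\mathbb H$ in $C^2$ as $L\to\infty$ and $\eta\to0$. The convergence is uniform over $\theta$ and over paths in $\mathcal K$.

*Tightness.* By Lemma 6(c), the conditional covariance of $T_k(x_k)$ converges uniformly to the Fisher information of the Gaussian family (8). On $\{X\subset\mathcal K_0\}$, the predictable covariance of $\mathcal M_n$ therefore converges to $-\nabla^2\mathbb H^{L,\eta}(\theta)$. Suppose the trace of this matrix is within $1/2$ of $\operatorname{tr}\Gamma$. Then Lenglart's inequality gives, for all $A,R>0$,
$$P(|\mathcal M_n|>R)\le A/R^2+P_\theta(\operatorname{tr}\Gamma>A-1)+\delta+o(1).$$
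By Section 3.1, $\Gamma$ is tight uniformly in $\theta$.

*Diagonal choice.* Given $\delta$, choose $\mathcal K$ as in Section 3.1. Then choose $L$ large and $\eta$ small, so that (18) and $\|\mathbb H^{L,\eta}-\mathbb H\|_{C^2}$ are at most $\delta$. For $n$ beyond some $n(\delta)$, all the remaining errors are at most $\delta$, outside events of probability at most $\delta$, uniformly in $\theta$. Letting $\delta=\delta_n\to0$ slowly enough gives parts 1–4. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Put $\Delta_n=\Delta_n(\theta)$ and $\Gamma_n=-\nabla^2\mathbb H_n(\theta)$. Then $\Gamma_n\to\Gamma$ by Proposition 9(3).

For $y\in[0,1]$, let $\theta_y=\theta+y\varepsilon u_n$, and let $p_y$ be the density of the data under $P'_{\theta_y}$. Put
$$\Lambda(y)=\varepsilon^{-2}\big(\mathbb H_n(\theta_y)-\mathbb H_n(\theta)\big).$$
The map $y\mapsto p_y$ is absolutely continuous at almost every data point, and
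$$\partial_y\big(e^{-\Lambda(y)}p_y\big)=e^{-\Lambda(y)}\,u_n\cdot\big(\varepsilon\mathcal S_n(\theta_y)-\Delta_n(\theta_y)\big)\,p_y .$$
Integrate over $y$ and over $A_R=\mathcal E_n\cap\{\sup_y|\Lambda(y)|\le R\}$. By Proposition 9(2), for every $R$,
$$\int_{A_R}\big|p_1-e^{\Lambda(1)}p_0\big|\to0. \tag{19}$$

Expand $\mathbb H_n$ around $\theta$, and also around $\theta_1$. Parts 3 and 4 of Proposition 9 show that $\sup_y|\Lambda(y)|$ is tight under both $P_\theta$ and $P_{\theta_1}$. They also show that, under $P_\theta$,
$$\Lambda(1)=u^\top\Delta_n-\tfrac12u^\top\Gamma_nu+o_P(1).$$
By part 1, (19) holds for the original densities too. Letting $R\to\infty$ proves the likelihood expansion. It also proves that $P^n_{\theta_1}$ is contiguous to $P^n_\theta$.

We identify the limit by a classical argument (see [11, Ch. 6]). Along a subsequence, $(\Delta_n,\hat X^n)\Rightarrow(\Delta,X)$ under $P_\theta$. For bounded continuous $g$, Le Cam's third lemma gives
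$$E_{\theta_1}g(\hat X^n)\to E\big[g(X)\exp(u^\top\Delta-\tfrac12u^\top\Gamma u)\big].$$
The left side also tends to $E_\theta g(X)$, by Proposition 9(1) and continuity of the law of $X$ in $\theta$. Hence
$$E[e^{u^\top\Delta}|X]=e^{u^\top\Gamma u/2}\qquad\text{for every }u.$$
So, given $X$, $\Delta$ has law $N(0,\Gamma)$. The limit does not depend on the subsequence. ∎

**Proof of Theorem 2.** Let $\hat\theta_n$ be a measurable maximizer of $\mathbb H_n$ on $\Theta$. By (1) and the identifiability hypothesis, $\mathbb H(\cdot,\theta)$ has its unique maximum at $\theta$ almost surely. Proposition 9(3) gives consistency.

With probability tending to one, $\nabla\mathbb H_n(\hat\theta_n)=0$. Taylor's formula then gives
$$\Delta_n=(\Gamma+o_P(1))\,\varepsilon^{-1}(\hat\theta_n-\theta).$$
The statement under $P_{\theta_n}$ follows from Theorem 1 and Le Cam's third lemma. ∎

**Random designs.** Condition on the design. By passing to almost surely convergent subsequences in (A2), the fixed-tuning estimates of Section 6 hold in probability.

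The choices of $L$ and $\eta$ depend on the $\lambda_m$ only through their upper and lower bounds. These can be fixed outside an event of probability $\delta$, so the diagonal choice still works. Proposition 9(2) holds after intersecting $\mathcal E_n$ with a design event of probability tending to one. In the proof of Theorem 1, append the interpolated empirical intensities to $\hat X^n$. Both theorems follow, with $\mathcal N$ independent of $(X,\lambda)$.

**Simultaneous observations under additive noise.** Separate tied times by moving each $t_i$ to a time $t_i'$ within distance $n^{-3}$. Given $X$, the squared Hellinger distance between the two data laws is at most $C\sum_i|X_{t_i}-X_{t_i'}|^2$. This tends to zero in probability, uniformly in $\theta$. The two models are thus asymptotically equal in total variation, and both theorems transfer.

**Proof of Corollary 3.** Rescale time to $[0,1]$. Let $n$ stand for Ogihara's $b_n$; it need not be an integer. Take $\Theta$ to be a small closed ball around the true parameter.

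His condition [A2] is a uniform law of large numbers for the design on disjoint intervals of a length that is $o(n^{-1/2})$. Tiling by these intervals gives (A2) in probability, with $\lambda_m(t)$ equal to his $a_t^m$. So Theorem 1 applies, with $J=\operatorname{diag}(a_t^m/v_m)$.

Put $A=J^{1/2}c(\vartheta)J^{1/2}$ and $A_*=J^{1/2}c(\theta)J^{1/2}$. For $y,y_*>0$,
$$\int_0^\infty\frac{d\omega}{y+\omega^2}=\frac\pi{2\sqrt y},\qquad \int_0^\infty\log\frac{y+\omega^2}{y_*+\omega^2}\,d\omega=\pi(\sqrt y-\sqrt{y_*}).$$
Therefore (1) becomes
$$\mathbb H(\vartheta,\theta)=\int_0^1\Big\{\tfrac14\operatorname{tr}\big[A^{-1/2}(A-A_*)\big]-\tfrac12\operatorname{tr}\big(A^{1/2}-A_*^{1/2}\big)\Big\}dt .$$
In dimension two, Ogihara's function $\varphi$ satisfies $\varphi(\operatorname{tr}A,\det A)=\sqrt2\operatorname{tr}A^{1/2}$. Also,
$$A^{-1/2}=\frac{\operatorname{adj}A+\sqrt{\det A}\,\mathrm{Id}}{\sqrt{\det A}\,\operatorname{tr}A^{1/2}} .$$
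Substituting these identities shows that $\mathbb H(\cdot,\theta)$ is his function $\mathcal Y_1$. Hence $\Gamma=\Gamma_1$.

His Theorem 2.1 states that $\Gamma_1>0$ almost surely, and that the normalized error of his estimator converges stably to $\Gamma_1^{-1/2}\mathcal N$. By Theorem 1, this is the efficient limit law. ∎
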